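\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\Sst}{\mathcal{S}}
\newcommand{\Jac}{\mathcal{J}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
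\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Linearization of the Mostow decomposition]
{Linearization of the Mostow decomposition \\ and nonlinear convexity \\ for reductive subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be a reductive subgroup of a real or complex reductive group~$G$, with compatible maximal compact subgroups $L\subseteq K$. We prove that the nearest-point projection $G/K\to H/L$ becomes linear after an analytic change of variables preserving every $K$-orbit. Thus Kostant's nonlinear convexity theorem extends to an arbitrary~$H$: the images of the $K$-orbits are described by the branching cone of the pair $(G,H)$. We also show that the same cone serves all equivariant nonexpanding retractions, both of symmetric spaces and of the buildings of split $p$-adic groups.
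\end{abstract}

\maketitle

\section{Introduction}

\subsection{}

Let $G$ be a connected reductive group, real or complex, and $H\subseteq G$ be a connected reductive subgroup. Choose a Cartan involution of $G$ preserving~$H$. It determines maximal compact subgroups $K\subseteq G$ and $L\subseteq H$ and decompositions $\g=\kk\oplus\p$ and $\h=\lf\oplus\p_H$ of the Lie algebras. Let $E$ be the orthogonal complement of $\p_H$ in~$\p$. The study of $K$-orbits on $G/H$ starts from the following result.

\begin{theorem}[Mostow \cite{Mos-dec}]\label{t:Mos}
The map
$$\p_H\times E\times K\to G,\qquad(y,x,k)\mapsto\exp(y)\exp(x)k,$$
is a real analytic diffeomorphism.
\end{theorem}

It yields the Karpelevich--Mostow fibration $G/H\simeq K\times^LE$ and identifies the space of $K$-orbits with~$E/L$. In terms of the symmetric space $M=G/K$, the map $\exp(y)\exp(x)K\mapsto\exp(y)K$ is the nearest-point projection $\pi$ onto the totally geodesic submanifold $N=H/L$.

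The same element of $G$ also has a Cartan decomposition $\exp(z)k'$, with $z\in\p$ and $k'\in K$. The two decompositions are related by
\begin{equation}\label{eq:nonlin}
\exp(2z)=\exp(y)\exp(2x)\exp(y).
\end{equation}
Which pairs consisting of the $K$-orbit of $z$ and the $L$-orbit of $y$ can occur? For the linearized equation $z=x+y$ the answer is known. The pairs fill a convex polyhedral cone $\Cone(G,H)$ in a product of two Weyl chambers, called the \emph{branching cone} (see~\ref{ss:cone}).

\subsection{}

Our interest in \eqref{eq:nonlin} comes from Batyrev's conjecture \cite{BHHK} that the orbit space of a maximal compact subgroup on a spherical homogeneous variety is the same polyhedral cone which appears over a non-Archimedean field. Timashev \cite{Tim} proved that the two spaces are homeomorphic by passing through a moment polytope, and asked for a direct construction.

For non-spherical varieties the orbit space need not be a polyhedral cone. One may still look for a natural map from it onto such a cone, defined in the same way over all local fields and having the same image over each of them. The homogeneous variety $(G\times H)/\diag H$, whose complexity can be arbitrary, has orbit space $L\backslash G/K$, and the above pair of orbits is a natural candidate for this map.

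\subsection{}

Nonlinear problems of this kind are known to agree with their linearizations in two classical situations.

The first one concerns projections along the unipotent radical of a parabolic subgroup. Kostant \cite{Kos} showed that the Iwasawa projection and the orthogonal projection onto a Cartan subspace have the same image on each $K$-orbit. Duistermaat \cite{Dui} explained this by an analytic change of variables turning one projection into the other. For Levi subgroups see \cite{Foth}, \cite{AM}, and, in the case of buildings,~\cite{HKM}.

The second one is Thompson's conjecture on singular values of products and eigenvalues of sums, which corresponds to the diagonal subgroup of $H\times H$. It was established, in various degrees of generality, by Klyachko \cite{Kly}, Alekseev--Meinrenken--Woodward \cite{AMW}, Evens--Lu \cite{EL}, and Kapovich--Leeb--Millson \cite{KLM1},~\cite{KLM2}.

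Both situations can be expressed through the multiplication in the solvable factor of an Iwasawa decomposition. A general subgroup $H$ offers no such description, and we know of no earlier result covering it.

\subsection{}

In this paper we treat an arbitrary~$H$. Our main result (Theorem~\ref{t:lin}) provides an $L$-equivariant analytic diffeomorphism $\Psi$ of $\p$ which preserves every $K$-orbit and satisfies
$$\pi\bigl(\exp\Psi(x+y)\cdot K\bigr)=\exp(y)\cdot K,\qquad\forall x\in E,\ y\in\p_H.$$
In particular, the answer for \eqref{eq:nonlin} is exactly $\Cone(G,H)$. This consequence persists if $\pi$ is replaced by any $H$-equivariant retraction which does not increase distances (Theorem~\ref{t:conv}). For split groups it also persists if symmetric spaces are replaced by Bruhat--Tits buildings (Theorem~\ref{t:loc}). For $(G\times H)/\diag H$ we thus obtain a map of the desired kind, and it is a homeomorphism when this variety is spherical (Corollary~\ref{c:orb}). The stratified form of Batyrev's conjecture is not addressed here.

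The new ingredient is a property of the fibers of~$\pi$. Their tangent spaces are swept out by subspaces of $\h^\perp\subseteq\g$ on which the invariant form is nonnegative (Proposition~\ref{p:space}). It was suggested by the theory of $G/K$-valued moment maps \cite{AMM}, \cite{AMW}, though we use no symplectic geometry in the proof. The final step of the linearization is a deformation argument in the manner of~\cite{Dui}. For Theorems \ref{t:conv} and~\ref{t:loc} we adapt the method of \cite{KLM1}, \cite{KLM2}, where polygons arise as fixed points of nonexpanding maps.

\subsection{}

The paper is organized as follows. Notation and background on symmetric spaces and buildings are collected in~\S\ref{s:prelim}. The theorems are formulated and proved in~\S\ref{s:res}, and \S\ref{s:ex} contains examples.

\section{Preliminaries}
\label{s:prelim}

\subsection{}

Complex groups are regarded as real ones, and ``analytic'' means real analytic. Except when we deal with buildings, the notation is as follows:
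\begin{itemize}
\item $H\subseteq G\subseteq\GL_n(\RR)$ are the identity components of real reductive algebraic groups, both stable under $\theta(g)=(g^{\top})^{-1}$ (by \cite{Mos-sa}, this can be achieved by conjugation);
\item $K=G^\theta$ and $L=H^\theta$, while $\p\subseteq\g$ and $\p_H\subseteq\h$ are the $(-1)$-eigenspaces of~$\theta$;
\item $(\cdot\,,\cdot)$ is a symmetric bilinear form on $\g$ invariant under $G$ and~$\theta$, positive definite on $\p$ and negative definite on~$\kk$;
\item $\langle\xi,\eta\rangle=-(\xi,\theta\eta)$ is the associated Euclidean product, with norm~$|\cdot|$;
\item $\h^\perp$ is the orthogonal complement of $\h$ in $\g$ (the same for both forms), $\pr:\g\to\h$ is the projection along it, and $E=\p\cap\h^\perp$;
\item $M=G/K$ has base point $o$ and the invariant metric given by $(\cdot\,,\cdot)$, $N=Ho$, and $\Exp:\p\to M$ is the diffeomorphism $z\mapsto\exp(z)o$.
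\end{itemize}
For $z\in\p$ the operator $\ad z$ is symmetric with respect to $\langle\cdot\,,\cdot\rangle$ and interchanges $\kk$ and~$\p$. The projection $\pr$ commutes with~$\theta$, and $[\h,\h^\perp]\subseteq\h^\perp$. The nearest-point projection $\pi:M\to N$ is analytic and $H$-equivariant, and $\pi^{-1}(o)=\Exp E$.

\subsection{}\label{ss:exp}

We write $\xi p\in T_pM$ for the velocity vector of $\xi\in\g$ at $p\in M$. The kernel of $\xi\mapsto\xi p$ is conjugate to~$\kk$. Hence it has zero intersection with any subspace on which $(\cdot\,,\cdot)$ is nonnegative.

Let $p=\Exp z$ and $A=\ad z$, and identify $T_pM$ with $T_oM=\p$ by means of~$\exp z$. Then for $w\in\p$ and $\xi\in\kk$ we have
\begin{equation}\label{eq:dexp}
d_z\Exp(w)=\frac{\sinh A}{A}\,w,\qquad(w+\xi)p=(\cosh A)w-(\sinh A)\xi.
\end{equation}
The first formula is \cite[Ch.\,IV, Thm.\,4.1]{Hel}, and the second one gives the $\p$-component of $e^{-A}(w+\xi)$.

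The function $\ell(t)=\coth t-1/t$ is odd and analytic on~$\RR$, and $|\ell(t)|<1$. Put
$$\iota_z(w)=w+\ell(\ad z)w,\qquad w\in\p.$$
The second summand lies in~$\kk$, so the form $(\cdot\,,\cdot)$ is positive definite on~$\iota_z(\p)$. By \eqref{eq:dexp},
\begin{equation}\label{eq:iota}
\bigl(\iota_z(w)+\xi\bigr)\Exp z=d_z\Exp\bigl(w+[\xi,z]\bigr),\qquad\forall w\in\p,\ \xi\in\kk.
\end{equation}

\subsection{}\label{ss:cone}

Let $\af^+\subseteq\p$ and $\af_H^+\subseteq\p_H$ be closed Weyl chambers. They parametrize the $K$-orbits in $\p$ and the $L$-orbits in~$\p_H$. We denote by $\mu^*\in\af_H^+$ the point in the orbit of~$-\mu$. The \emph{vector distance} $\kappa(p,q)\in\af^+$ is defined by the condition that the pair $(p,q)$ is $G$-equivalent to $(o,\Exp\kappa(p,q))$. The vector distance $\kappa_H$ on $N$ is defined likewise, and $\kappa_H(q,p)=\kappa_H(p,q)^*$.

The branching cone is the set
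$$\Cone(G,H)=\bigl\{(\lambda,\mu)\in\af^+\times\af_H^+\bigm|\mu\in\pr(\Ad(K)\lambda)\bigr\}.$$
It is a convex polyhedral cone by the real version of Kirwan's convexity theorem \cite[Thm.\,3.1]{OS}. For complex groups its inequalities are given by Schubert calculus \cite{BS},~\cite{Res}.

\subsection{}\label{ss:build}

Let $\HH\subseteq\GG$ be split connected reductive groups over~$\QQ$, and $F$ be a local field of characteristic zero. The trace form of a faithful representation of $\GG$ gives rational Euclidean structures on the cocharacter spaces of split maximal tori of both groups. We use them to identify cocharacters with weights over~$\QQ$, and we take the dominant chambers for $\af^+$ and~$\af_H^+$. The irreducible modules are denoted by $V_\GG(\lambda)$ and~$V_\HH(\mu)$.

For $F=\RR$ or~$\CC$, let $N_F\subseteq M_F$ be the symmetric spaces of $\HH(F)$ and $\GG(F)$. For non-Archimedean~$F$, let $N_F$ and $M_F$ be their extended Bruhat--Tits buildings. By \cite[Thm.\,2.2.1]{Lan} there is an $\HH(F)$-equivariant isometric embedding $N_F\subseteq M_F$ which maps apartments affinely into apartments, in accordance with the inclusions of split tori. We fix one.

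In all cases $M_F$ is a proper CAT(0) space, $N_F$ is closed and convex in it, and $\HH(F)$ acts on $N_F$ cocompactly. Vector distances in buildings are measured in apartments. They are continuous and invariant under the respective groups.

\subsection{}\label{ss:cat}

Let $M$ be any proper CAT(0) space, with metric $d$ and ideal boundary~$\partial M$. A map is \emph{nonexpanding} if it is $1$-Lipschitz. We denote by $b_\omega$ a Busemann function of $\omega\in\partial M$, by $\angle_p$ the angle at~$p$, and by $\angle=\sup_p\angle_p$ the Tits angle on~$\partial M$. We need the following facts \cite[II.3.6, II.8.13, II.9.2, II.9.3, II.9.8]{BH}, where $p\ne q$ are points of~$M$:
\begin{enumerate}
\item[(a)] the right derivative of $d(p,\cdot)$ at $q$ along the ray from $q$ to $\omega$ equals $-\cos\angle_q(p,\omega)$;
\item[(b)] $\angle_p(q,\omega)+\angle_q(p,\omega)$ does not exceed the straight angle;
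\item[(c)] if $q_n\to\omega$, then $d(p,q_n)-d(q,q_n)\to b_\omega(p)-b_\omega(q)$ and $\angle_p(q_n,\omega')\to\angle_p(\omega,\omega')$;
\item[(d)] $\angle_p(\omega,\omega')\to\angle(\omega,\omega')$ as $p$ tends to $\omega$ along a ray.
\end{enumerate}

A \emph{vector at infinity} $\alpha$ is a point of the cone over~$\partial M$, i.e., a length $|\alpha|\ge0$ together with a direction. We put $\alpha\cdot\beta=|\alpha||\beta|\cos\angle(\alpha,\beta)$ and regard the points of $\partial M$ as unit vectors. Let $\varphi_\alpha:M\to M$ move each point by the distance $|\alpha|$ along the ray in the direction of~$\alpha$. This map is nonexpanding, because the distance between asymptotic rays is convex and bounded.

In a symmetric space or a building, $\kappa(p,\varphi_\alpha(p))$ does not depend on $p$ and is called the \emph{type} of~$\alpha$. Moreover, any segment extends to a ray, so for any $p,q$ there exists $\alpha$ with $\varphi_\alpha(p)=q$.

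\section{Main results}
\label{s:res}

\subsection{}

We begin with the linearization theorem.

\begin{theorem}\label{t:lin}
There exists an analytic map $\psi:\p\to K$, equivariant under conjugation by~$L$, such that $\Psi(z)=\Ad(\psi(z))z$ is an analytic diffeomorphism of $\p$ and
$$\pi\bigl(\Exp\Psi(z)\bigr)=\Exp(\pr z),\qquad\forall z\in\p.$$
\end{theorem}

\begin{corollary}\label{c:conv}
For every $z\in\p$ we have $\pi(K\Exp z)=\Exp\pr(\Ad(K)z)$. For every $y\in\p_H$ there is an analytic diffeomorphism $x\mapsto x'$ of $E$ such that $\exp(y)\exp(2x')\exp(y)$ is $K$-conjugate to $\exp(2x+2y)$.
\end{corollary}

\begin{proof}
The diffeomorphism $\Exp\circ\Psi$ maps $\Ad(K)z$ onto $K\Exp z$, and maps $y+E$ onto the fiber $\exp(y)\Exp E$ of~$\pi$. For the last claim, represent a point $go$ by the matrix~$gg^\top$.
\end{proof}

\begin{corollary}\label{c:orb}
Let $G$ and $H$ be complex and $X=(G\times H)/\diag H$. The map
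$$\Log:X/(K\times L)\simeq M/L\to\af^+\times\af_H^+,\qquad p\mapsto\bigl(\kappa(o,p),\kappa_H(o,\pi(p))\bigr),$$
has image $\Cone(G,H)$. Its fiber over $(\lambda,\mu)$ is homeomorphic to the symplectic quotient of the flag variety $\Ad(K)\lambda$ by $L$ at the level~$\mu$. If $X$ is spherical, then $\Log$ is a homeomorphism onto $\Cone(G,H)$.
\end{corollary}

\begin{proof}
The homeomorphism $\p/L\to M/L$ induced by $\Exp\circ\Psi$ turns $\Log$ into the map which records the $K$-orbit of $z$ and the $L$-orbit of~$\pr z$. Under the identification $\p=i\kk\simeq\kk^*$, the projection $\pr$ is the moment map of $L$ on each coadjoint orbit. This gives the first two claims. If $X$ is spherical, then every flag variety of $G$ is a spherical $H$-variety, so its nonempty symplectic quotients are points~\cite{HW}. Then $\Log$ is a proper continuous bijection onto the cone.
\end{proof}

To prove Theorem~\ref{t:lin}, we isolate the property of $\pi$ responsible for it. Let $\rho:M\to N$ be an analytic $H$-equivariant retraction. By equivariance,
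\begin{equation}\label{eq:equiv}
d_p\rho(\eta p)=\eta\rho(p),\qquad\forall\eta\in\h,
\end{equation}
so $\rho$ is a submersion. We call $\rho$ \emph{spacelike} if there exists an analytic $H$-equivariant family of subspaces $\n_p\subseteq\h^\perp$, $p\in M$, such that
$$(\nu,\nu)\ge0\quad\forall\nu\in\n_p,\qquad\text{and}\qquad\{\nu p\mid\nu\in\n_p\}=\ker d_p\rho.$$
By~\ref{ss:exp}, the map $\nu\mapsto\nu p$ is then injective on~$\n_p$, whence $\dim\n_p=\dim E$.

\begin{proposition}\label{p:space}
The nearest-point projection $\pi$ is spacelike.
\end{proposition}

\begin{proof}
Fix $x\in E$ and put $p=\Exp x$, $A=\ad x$. Note that $A\h\subseteq\h^\perp$. Let $\Jac$ be the space of the functions $U:\RR\to\g$ such that
$$U''=A^2U,\qquad U(0)\in\h,\qquad U'(0)\in\h^\perp.$$
Its $\p$-valued elements are Jacobi fields along the geodesic from $o$ to~$p$, but we need the $\kk$-valued ones as well.

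For $U\in\Jac$, both $\langle U',U\rangle$ and $\langle AU,U\rangle$ vanish at $t=0$, and
$$\frac{d}{dt}\bigl(\langle U',U\rangle\pm\langle AU,U\rangle\bigr)=|U'|^2+|AU|^2\pm2\langle AU,U'\rangle=|U'\pm AU|^2.$$
Therefore
\begin{equation}\label{eq:ineq}
2\bigl|\langle AU,U\rangle\bigr|\le2\langle U',U\rangle=\frac{d}{dt}|U|^2,\qquad\forall t\ge0.
\end{equation}
In particular, $|U|$ does not decrease on $[0,1]$. So the map $\Jac\to\g$, $U\mapsto U(1)$, is injective, and it is bijective by dimension. Define a symmetric operator $T$ on $\g$ by
$$\langle TU(1),V(1)\rangle=2\int_0^1\langle AU,V\rangle\,dt,\qquad U,V\in\Jac.$$
Integration of \eqref{eq:ineq} gives $|\langle Tu,u\rangle|\le|u|^2$ for all $u\in\g$. Since $T$ is symmetric, $\|T\|\le1$. The space $\Jac$ is $\theta$-stable and $A$ anticommutes with~$\theta$, so $T$ interchanges $\kk$ and~$\p$.

For $v\in E$ consider
$$U(t)=\frac{\sinh tA}{A}\,v,\qquad u=U(1)\in\p,\qquad\nu_v=e^A(u-Tu).$$
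Here $U\in\Jac$. Put $\n_p=\{\nu_v\mid v\in E\}$. Since $e^A=\Ad(\exp x)$ and $Tu\in\kk$, we have
$$(\nu_v,\nu_v)=|u|^2-|Tu|^2\ge0,$$
and $\nu_vp=d_x\Exp(v)$ by~\eqref{eq:dexp}. The latter vectors fill the tangent space of the fiber $\Exp E$ of~$\pi$.

Let us check that $\nu_v\in\h^\perp$. For $\eta\in\h$ the function $V(t)=e^{tA}\eta$ belongs to~$\Jac$, because $A\eta\in\h^\perp$. The Wronskian $\langle U',V\rangle-\langle U,V'\rangle$ is constant and vanishes at $t=0$. Hence
$$2\langle AU,V\rangle=2\langle U,V'\rangle=\frac{d}{dt}\langle U,V\rangle.$$
As $U(0)=0$, integration gives $\langle Tu,e^A\eta\rangle=\langle u,e^A\eta\rangle$. The operator $e^A$ is symmetric, so this means that $\langle\nu_v,\eta\rangle=0$.

The construction is analytic and $L$-equivariant in~$x$. By Theorem~\ref{t:Mos} we have $M\simeq H\times^LE$, so the rule $\n_{hp}=\Ad(h)\n_p$ extends it to the required family on~$M$.
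\end{proof}

\begin{proposition}\label{p:Euler}
Let $\rho$ be a spacelike retraction and $f=\Exp^{-1}\circ\rho\circ\Exp:\p\to\p_H$. Then $d_0f=\pr$, and there is an analytic $L$-equivariant map $a:\p\to\kk$ with $a(0)=0$ such that
\begin{equation}\label{eq:Euler}
d_zf\bigl(z+[a(z),z]\bigr)=f(z),\qquad\forall z\in\p.
\end{equation}
\end{proposition}

\begin{proof}
Given $z\in\p$, put $p=\Exp z$, $y=f(z)$, and
$$\Pi_z=\iota_y(\p_H)\oplus\n_p\subseteq\h\oplus\h^\perp.$$
This subspace has dimension $\dim\p$, and the form $(\cdot\,,\cdot)$ is nonnegative on it. Therefore both the projection $\Pi_z\to\p$ along $\kk$ and the evaluation map $\Pi_z\to T_pM$ are isomorphisms.

For $w\in\p$ let $\zeta\in\Pi_z$ be the element with $\p$-component~$w$. Write
$$\zeta=\iota_z(w)+\sigma_z(w),\qquad D_z(w)=w+[\sigma_z(w),z].$$
The linear map $\sigma_z:\p\to\kk$ defined in this way depends on $z$ analytically and $L$-equivariantly. By \eqref{eq:iota} we have $\zeta p=d_z\Exp(D_zw)$. It follows that $D_z$ is invertible.

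The element $\pr\zeta$ lies in $\iota_y(\p_H)$ and has $\p$-component $\pr w$, so it equals $\iota_y(\pr w)$. The difference $\zeta-\pr\zeta$ lies in~$\n_p$. Thus \eqref{eq:equiv} and \eqref{eq:iota} give
$$d_p\rho(\zeta p)=\iota_y(\pr w)\Exp y=d_y\Exp(\pr w).$$
In other words,
\begin{equation}\label{eq:lift}
d_zf\bigl(w+[\sigma_z(w),z]\bigr)=\pr w,\qquad\forall z,w\in\p.
\end{equation}

We use this identity twice. Substituting $w=D_z^{-1}v$, we get
$$d_zf(v)=\pr\bigl(v-[\sigma_z(D_z^{-1}v),z]\bigr).$$
In particular, $d_0f=\pr$. Since $f(0)=0$, integration along the segment from $0$ to $z$ yields
$$f(z)=\pr\bigl(z+[c(z),z]\bigr),\qquad\text{where}\quad c(z)=-\int_0^1t\,\sigma_{tz}(D_{tz}^{-1}z)\,dt\in\kk.$$
Now substitute $w=z+[c(z),z]$ into~\eqref{eq:lift}. The result is \eqref{eq:Euler} with
$$a(z)=c(z)+\sigma_z\bigl(z+[c(z),z]\bigr).$$
This map is analytic and $L$-equivariant, and it vanishes at~$0$.
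\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lin}]
We prove the assertion for any spacelike retraction $\rho$ in place of~$\pi$, which suffices by Proposition~\ref{p:space}. Let $f$ and $a$ be as in Proposition~\ref{p:Euler}. Since $a(0)=0$, the map $a_t(z)=a(tz)/t$ extends analytically to all $(t,z)\in\RR\times\p$. For $z\in\p$ consider the differential equation
$$k'(t)k(t)^{-1}=a_t\bigl(\Ad(k(t))z\bigr),\qquad k(0)=e,$$
on the compact group~$K$. Its solution exists for all $t$ and depends on $z$ analytically and $L$-equivariantly. Put $\psi(z)=k(1)$.

The curve $\Ad(k(t))z$ is a trajectory of the time-dependent analytic vector field $v\mapsto[a_t(v),v]$ on~$\p$. This field is tangent to the compact $K$-orbits, hence complete. Thus its time-one map $\Psi$ is an analytic diffeomorphism.

The curve $\gamma(t)=t\Ad(k(t))z$ satisfies $t\gamma'=\gamma+[a(\gamma),\gamma]$. By \eqref{eq:Euler},
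$$t\,\frac{d}{dt}f(\gamma(t))=f(\gamma(t)).$$
So $f(\gamma(t))/t$ is constant for $t>0$. Its value at $t=1$ is $f(\Psi(z))$, and its limit as $t\to0$ is $d_0f(z)=\pr z$.
\end{proof}

\begin{remark}
The proof does not use that $H$ is algebraic. It applies to any complete totally geodesic submanifold $N\ni o$ of~$M$, if one takes for $H$ the connected subgroup with Lie algebra $[\p_H,\p_H]\oplus\p_H$, where $\p_H=T_oN$.
\end{remark}

\subsection{}

The description of the images of $K$-orbits requires much less of a retraction. Even differentiability is unnecessary.

\begin{theorem}\label{t:conv}
For every $H$-equivariant nonexpanding retraction $\rho:M\to N$ and every $z\in\p$ we have
$$\rho(K\Exp z)=\Exp\pr(\Ad(K)z).$$
\end{theorem}

We compare different retractions by a condition at infinity. Let $N$ be a nonempty closed convex subset of a proper CAT(0) space~$M$. Let $\alpha$ and $\beta$ be vectors at infinity of $M$ and~$N$, respectively. Following \cite{KLM1}, we call the pair $(\alpha,\beta)$ \emph{semistable} if
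$$\alpha\cdot\omega+\beta\cdot\omega\le0,\qquad\forall\omega\in\partial N.$$

\begin{proposition}\label{p:fix}
Let $\rho:M\to N$ be a nonexpanding retraction and $\Phi=\varphi_\beta\circ\rho\circ\varphi_\alpha:N\to N$. Then $\delta=\inf_{q\in N}d(q,\Phi(q))$ vanishes if and only if $(\alpha,\beta)$ is semistable.
\end{proposition}

\begin{proof}
Let $\omega\in\partial N$. Since $\rho$ is nonexpanding and fixes a ray going to~$\omega$, we have $b_\omega\circ\rho\le b_\omega$. For $q\in M$ choose $q_1\ne q$ on the ray from $q$ to~$\omega$. Then $b_\omega\le d(q_1,\cdot)+b_\omega(q_1)$, with equality at~$q$. By~\ref{ss:cat}(a), the right derivative of $b_\omega$ at $q$ in the direction of $\alpha$ is at most $-\cos\angle_q(\omega,\alpha)\le-\cos\angle(\omega,\alpha)$. Hence $b_\omega\circ\varphi_\alpha\le b_\omega-\alpha\cdot\omega$, and similarly for~$\beta$. As $b_\omega$ is nonexpanding, we obtain $\delta\ge\alpha\cdot\omega+\beta\cdot\omega$. So $\delta=0$ implies semistability.

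Suppose now that $\delta>0$. We find a destabilizing direction by approximating $\Phi$ with strict contractions, as in~\cite{GV}. Fix $o\in N$. Assign to $q\in N$ the point of the segment $[o,\Phi(q)]$ at the distance $(1-1/n)\,d(o,\Phi(q))$ from~$o$. This is a strict contraction of~$N$, so it has a fixed point~$q_n$. Then
$$\frac1n\,d(o,\Phi(q_n))=d(o,\Phi(q_n))-d(o,q_n)=d(q_n,\Phi(q_n))\ge\delta.$$
The points $\varphi_\alpha(q_n)$, $r_n=\rho(\varphi_\alpha(q_n))$ and $\Phi(q_n)=\varphi_\beta(r_n)$ lie within the distance $|\alpha|+|\beta|$ of~$q_n$. After passing to a subsequence, they all converge, together with~$q_n$, to one point $\omega\in\partial N$. By~\ref{ss:cat}(c), for any $p\in N$ we get
\begin{equation}\label{eq:low}
\liminf\bigl(d(p,\Phi(q_n))-d(p,q_n)\bigr)\ge\delta.
\end{equation}

By~\ref{ss:cat}(a),(b), the right derivative of $d(p,\cdot)$ at a point $q$ in the direction of $\alpha$ is at most $\cos\angle_p(q,\alpha)$. By~\ref{ss:cat}(c), this bound tends to $\cos\angle_p(\omega,\alpha)$ uniformly for $q\in[q_n,\varphi_\alpha(q_n)]$. Consequently
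$$\limsup\bigl(d(p,\varphi_\alpha(q_n))-d(p,q_n)\bigr)\le|\alpha|\cos\angle_p(\omega,\alpha).$$
The same holds for $\beta$ and~$r_n$. Furthermore, $d(p,r_n)\le d(p,\varphi_\alpha(q_n))$, because $\rho(p)=p$. Adding these estimates and using \eqref{eq:low}, we find
$$\delta\le|\alpha|\cos\angle_p(\omega,\alpha)+|\beta|\cos\angle_p(\omega,\beta).$$
Let $p$ tend to $\omega$ along a ray. By~\ref{ss:cat}(d), $\alpha\cdot\omega+\beta\cdot\omega\ge\delta>0$.
\end{proof}

Now let $N\subseteq M$ be either our pair of symmetric spaces or a pair $N_F\subseteq M_F$ from~\ref{ss:build}. In the second case put $H=\HH(F)$. Denote by $\Sst$ the set of $(\lambda,\mu)\in\af^+\times\af_H^+$ for which there exists a semistable pair of types $(\lambda,\mu^*)$. For a retraction $\rho$ put
$$\Cone_\rho=\bigl\{\bigl(\kappa(q,p),\kappa_H(q,\rho(p))\bigr)\bigm|q\in N,\ p\in M\bigr\}.$$

\begin{proposition}\label{p:sst}
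If $\rho$ is $H$-equivariant and nonexpanding, then $\Cone_\rho=\Sst$.
\end{proposition}

\begin{proof}
Let $(\lambda,\mu)\in\Cone_\rho$ come from points $q,p$. Choose vectors at infinity $\alpha$ of $M$ and $\beta$ of $N$ such that $\varphi_\alpha(q)=p$ and $\varphi_\beta(\rho(p))=q$. Their types are $\lambda$ and~$\mu^*$, and $\Phi(q)=q$. By Proposition~\ref{p:fix}, $(\lambda,\mu)\in\Sst$.

Conversely, take a semistable pair $(\alpha,\beta)$ of types $(\lambda,\mu^*)$. Proposition~\ref{p:fix} gives points $q_n\in N$, $p_n=\varphi_\alpha(q_n)$ and $q_n'=\Phi(q_n)$ such that
$$\kappa(q_n,p_n)=\lambda,\qquad\kappa_H(q_n',\rho(p_n))=\mu,\qquad d(q_n,q_n')\to0.$$
These conditions are preserved if each triple is translated by an element of~$H$. Since $H$ acts on $N$ cocompactly, we may assume that the triples stay in a compact set. A convergent subsequence shows that $(\lambda,\mu)\in\Cone_\rho$.
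\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:conv}]
Since $H$ acts on $N$ transitively, we may put $q=o$ in the definition of~$\Cone_\rho$. So the $L$-stable set $\rho(K\Exp\lambda)$ contains $\Exp\mu$ if and only if $(\lambda,\mu)\in\Cone_\rho$. The nearest-point projection is nonexpanding, whence $\Cone_\rho=\Sst=\Cone_\pi$ by Proposition~\ref{p:sst}. It remains to apply Corollary~\ref{c:conv}.
\end{proof}

\subsection{}

Finally we compare the Archimedean and non-Archimedean cases.

\begin{theorem}\label{t:loc}
Let $\HH\subseteq\GG$ and $F$ be as in~\ref{ss:build}. Let $\rho:M_F\to N_F$ be any $\HH(F)$-equivariant nonexpanding retraction, for instance, the nearest-point projection. Then
$$\Cone_\rho=\Cone\bigl(\GG(\CC),\HH(\CC)\bigr).$$
A pair of dominant weights $(\lambda,\mu)$ lies in $\Cone_\rho$ if and only if $V_\HH(n\mu)$ occurs in $V_\GG(n\lambda)$ for some $n>0$.
\end{theorem}

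\begin{proof}
By Proposition~\ref{p:sst}, we have to compute~$\Sst$. First we show that it is the closure of its set of rational points.

Fix a chamber at infinity in each of $M_F$ and~$N_F$. The cones over them contain unique vectors $\alpha$ and $\beta$ of any given types $\lambda$ and~$\mu^*$. Choose nested split maximal tori of $\HH$ and~$\GG$. The root hyperplanes of $\GG$ divide the real cocharacter space of the smaller torus into finitely many rational polyhedral cones~$\Sigma$. Their translates $h\Sigma$, $h\in\HH(F)$, cover the cone over~$\partial N_F$. Each translate lies in a single closed chamber for $\GG$ and in a single closed chamber for~$\HH$. Since any two chambers lie in a common apartment,
$$\alpha\cdot h\tau+\beta\cdot h\tau=(w\lambda,\tau)+(w'\mu^*,\tau),\qquad\forall\tau\in\Sigma,$$
where the elements $w,w'$ of the two Weyl groups do not depend on $\lambda,\mu,\tau$.

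Thus, for fixed chambers, semistability is given by a subset of a fixed finite list of rational linear inequalities on $(\lambda,\mu)$. Varying the chambers, we see that $\Sst$ is a finite union of rational polyhedral cones. This proves the first claim.

Now let $\lambda,\mu$ be dominant weights. A vector at infinity $\alpha$ of type $\lambda$ corresponds to an $F$-point of the closed $\GG$-orbit in the projective space of~$V_\GG(\lambda)$. Let $v\in V_\GG(\lambda)$ be an $F$-rational vector over this point. In the same way, $\beta$ gives a vector $v'\in V_\HH(\mu^*)$.

A cocharacter $\tau$ of $\HH$ defined over $F$ determines a vector at infinity of~$N_F$. Its stabilizer in $\GG$ is the parabolic subgroup $P(\tau)$ whose Lie algebra is the sum of the nonnegative weight spaces of~$\tau$. Choose a split maximal torus of $\GG$ containing the image of~$\tau$. By the Bruhat decomposition, $\alpha$ is the translate of some $w\lambda$ by an element of $P(\tau)(F)$. Hence $\alpha\cdot\tau=(w\lambda,\tau)$. This number is also the lowest $\tau$-weight occurring in~$v$, because $P(\tau)$ preserves the descending filtration by $\tau$-weights.

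Arguing similarly for~$\beta$, we conclude that $\alpha\cdot\tau+\beta\cdot\tau$ is the lowest $\tau$-weight in $v\otimes v'$. The directions of cocharacters are dense in $\partial N_F$ for the Tits angle. So $(\alpha,\beta)$ is semistable if and only if no cocharacter of $\HH$ over $F$ takes $v\otimes v'$ to zero in the limit. By the Hilbert--Mumford criterion over perfect fields \cite[\S4]{Kem}, this means that some homogeneous $\HH$-invariant of positive degree does not vanish at $v\otimes v'$.

The $F$-points are Zariski dense in flag varieties of split groups. The forms of degree $n$ on our product of two flag varieties constitute the module $V_\GG(n\lambda)^*\otimes V_\HH(n\mu)$. Therefore $(\lambda,\mu)\in\Sst$ if and only if this module contains a nonzero $\HH$-invariant for some $n>0$. This is the second assertion of the theorem.

It follows that $\Sst$ does not depend on~$F$. For $F=\CC$ it equals $\Cone(\GG(\CC),\HH(\CC))$ by Proposition~\ref{p:sst} and Corollary~\ref{c:conv}.
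\end{proof}

\begin{remark}
Theorems \ref{t:conv} and~\ref{t:loc} describe only images. We do not know whether every analytic equivariant nonexpanding retraction of a symmetric space can be linearized as in Theorem~\ref{t:lin}.
\end{remark}

\section{Examples}
\label{s:ex}

\begin{example}
Let $H=\exp\af$, where $\af\subseteq\p$ is a Cartan subspace with Weyl group~$W$. By Kostant's linear theorem \cite{Kos}, $\pr(\Ad(K)\lambda)$ is the convex hull of~$W\lambda$. Hence the nearest-point projection maps $K\Exp\lambda$ onto this polytope in the flat~$N$.

For instance, any positive definite Hermitian matrix is uniquely written as $e^{y/2}e^xe^{y/2}$, where $y$ is real diagonal and $x$ is Hermitian with zero diagonal. For matrices with eigenvalues $e^{\lambda_1},\dots,e^{\lambda_n}$, the possible $y$ are exactly the vectors majorized by~$\lambda$.
\end{example}

\begin{example}
Let $P\subseteq G$ be a parabolic subgroup with unipotent radical~$P_{\mathrm u}$, and $R$ be the identity component of its $\theta$-stable Levi subgroup. The projection $M\to Ro$ along the $P_{\mathrm u}$-orbits is spacelike. Indeed, one can take for every $\n_p$ the Lie algebra of~$P_{\mathrm u}$, which is isotropic and orthogonal to that of~$R$. For minimal~$P$, the proof of Theorem~\ref{t:lin} thus recovers the theorem of Duistermaat.

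A composition of spacelike retractions $\rho$ and $\rho'$ for nested subgroups is spacelike, with the subspaces $\n_p\oplus\n'_{\rho(p)}$. This accommodates non-reductive algebraic subgroups $H\ltimes U$, where $U$ is the unipotent radical. Choose $P$ and $\theta$ so that $U\subseteq P_{\mathrm u}$ and $H\subseteq R$, and follow the above projection by the nearest-point projection $Ro\to N$. The resulting retraction is $H$-equivariant, constant on $U$-orbits, and linearizable.
\end{example}

\begin{example}
Let $G=\SL_{mn}(\CC)$ and let $H$ be the image of $\SL_m(\CC)\times\SL_n(\CC)$ acting on $\CC^m\otimes\CC^n$. For general $m,n$ this is neither a Levi subgroup nor a symmetric one. Any positive definite matrix $C\in G$ is uniquely written as
$$C=(A\otimes B)^{1/2}e^x(A\otimes B)^{1/2},$$
where $A,B$ are positive definite of determinant~$1$, and $x$ is Hermitian with both partial traces $\tr_1x$, $\tr_2x$ equal to zero. The linear projection is
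$$\pr z=\frac1n\tr_2z\otimes1+\frac1m\,1\otimes\tr_1z.$$
So the possible triples of spectra of $\log C$, $n\log A$, $m\log B$ are exactly those of a traceless Hermitian matrix and its two partial traces. They are the solutions of the quantum marginal problem, with the traces normalized to zero.
\end{example}

\begin{example}
Let $G$ be complex and $V$ be a $G$-module with a $K$-invariant Hermitian norm. Let $v\in V$ have minimal length in its orbit, and $H$ be the identity component of its stabilizer. By the Kempf--Ness theorem \cite{KN}, the $H$-invariant function $go\mapsto\|g^{-1}v\|^2$ on $M$ is convex and attains its minimum exactly on~$N$.

By convexity, the descending gradient flow is nonexpanding. In particular, its trajectories are bounded and accumulate at points of~$N$. They converge, since the distance to any point of $N$ does not increase along them. The limit map $\rho$ is therefore an equivariant nonexpanding retraction, and Theorem~\ref{t:conv} applies to it.

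For example, the vector distances $\kappa(\rho(p),p)$ between the two ends of a trajectory fill the cone $\{\lambda\mid(\lambda,0)\in\Cone(G,H)\}$. This cone depends only on~$G/H$, not on $V$ or the norm.
\end{example}

\begin{example}
Let $G=H\times H$ contain $H$ diagonally. Then $M=N\times N$, and $\pi(p_1,p_2)$ is the midpoint $m$ of $[p_1,p_2]$. Let $\lambda_1,\lambda_2,\mu$ be the vector distances from a point $q\in N$ to $p_1,p_2,m$, and let $q'$ be the reflection of $q$ in~$m$. The triangle $q,p_1,q'$ has sides $\lambda_1,\lambda_2,2\mu$, and every triangle arises in this way. So Corollary~\ref{c:conv} specializes to Thompson's conjecture.

For $H=\SL_2(\CC)$, the variety in Corollary~\ref{c:orb} is the spherical variety $X=\SL_2^3/\SL_2$ considered in \cite{BHHK} and~\cite{Tim}. Its orbit space consists of the congruence classes of hyperbolic triangles $q,p_1,p_2$. The map $\Log$ records two sides and the median between them, and identifies this space with the cone
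$$|\lambda_1-\lambda_2|\le2\mu\le\lambda_1+\lambda_2.$$

Over a $p$-adic field the points $q,p_1,p_2$ span a tripod in a tree. The lengths $l_0,l_1,l_2$ of its legs lie in an octant, which plays the role of the valuation cone of~$X$. Here
$$\lambda_1=l_0+l_1,\qquad\lambda_2=l_0+l_2,\qquad\mu=l_0+\tfrac12|l_1-l_2|.$$
These formulas define a piecewise linear homeomorphism of the octant onto the same cone. Composing its inverse with $\Log$ identifies the orbit space of $X$ with the octant directly.
\end{example}

\begin{thebibliography}{99}

\bibitem{AMM} A.~Alekseev, A.~Malkin, E.~Meinrenken, \emph{Lie group valued moment maps}, J. Differential Geom. \textbf{48} (1998), 445--495.

\bibitem{AM} A.~Alekseev, E.~Meinrenken, \emph{Ginzburg--Weinstein via Gelfand--Zeitlin}, J. Differential Geom. \textbf{76} (2007), 1--34.

\bibitem{AMW} A.~Alekseev, E.~Meinrenken, C.~Woodward, \emph{Linearization of Poisson actions and singular values of matrix products}, Ann. Inst. Fourier \textbf{51} (2001), 1691--1717.

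\bibitem{BHHK} V.~Batyrev, M.~Harada, J.~Hofscheier, K.~Kaveh, \emph{Spherical amoebae and a spherical logarithm map}, arXiv:2403.09091.

\bibitem{BS} A.~Berenstein, R.~Sjamaar, \emph{Coadjoint orbits, moment polytopes, and the Hilbert--Mumford criterion}, J. Amer. Math. Soc. \textbf{13} (2000), 433--466.

\bibitem{BH} M.~Bridson, A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{Dui} J.\,J.~Duistermaat, \emph{On the similarity between the Iwasawa projection and the diagonal part}, M\'em. Soc. Math. France \textbf{15} (1984), 129--138.

\bibitem{EL} S.~Evens, J.-H.~Lu, \emph{Thompson's conjecture for real semisimple Lie groups}, The breadth of symplectic and Poisson geometry, Progr. Math. \textbf{232}, Birkh\"auser, 2005, 121--137.

\bibitem{Foth} P.~Foth, \emph{Generalized Kostant convexity theorems}, Proc. Amer. Math. Soc. \textbf{137} (2009), 297--301.

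\bibitem{GV} S.~Gaubert, G.~Vigeral, \emph{A maximin characterisation of the escape rate of non-expansive mappings in metrically convex spaces}, Math. Proc. Cambridge Philos. Soc. \textbf{152} (2012), 341--363.

\bibitem{HKM} T.~Haines, M.~Kapovich, J.~Millson, \emph{Ideal triangles in Euclidean buildings and branching to Levi subgroups}, J. Algebra \textbf{361} (2012), 41--78.

\bibitem{Hel} S.~Helgason, \emph{Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.

\bibitem{HW} A.~Huckleberry, T.~Wurzbacher, \emph{Multiplicity-free complex manifolds}, Math. Ann. \textbf{286} (1990), 261--280.

\bibitem{KLM1} M.~Kapovich, B.~Leeb, J.~Millson, \emph{Convex functions on symmetric spaces, side lengths of polygons and the stability inequalities for weighted configurations at infinity}, J. Differential Geom. \textbf{81} (2009), 297--354.

\bibitem{KLM2} M.~Kapovich, B.~Leeb, J.~Millson, \emph{Polygons in buildings and their refined side lengths}, Geom. Funct. Anal. \textbf{19} (2009), 1081--1100.

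\bibitem{Kem} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978), 299--316.

\bibitem{KN} G.~Kempf, L.~Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. \textbf{732}, Springer, 1979, 233--243.

\bibitem{Kly} A.~Klyachko, \emph{Random walks on symmetric spaces and inequalities for matrix spectra}, Linear Algebra Appl. \textbf{319} (2000), 37--59.

\bibitem{Kos} B.~Kostant, \emph{On convexity, the Weyl group and the Iwasawa decomposition}, Ann. Sci. \'Ecole Norm. Sup. \textbf{6} (1973), 413--455.

\bibitem{Lan} E.~Landvogt, \emph{Some functorial properties of the Bruhat--Tits building}, J. Reine Angew. Math. \textbf{518} (2000), 213--241.

\bibitem{Mos-dec} G.\,D.~Mostow, \emph{Some new decomposition theorems for semi-simple groups}, Mem. Amer. Math. Soc. \textbf{14} (1955), 31--54.

\bibitem{Mos-sa} G.\,D.~Mostow, \emph{Self-adjoint groups}, Ann. of Math. \textbf{62} (1955), 44--55.

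\bibitem{OS} L.~O'Shea, R.~Sjamaar, \emph{Moment maps and Riemannian symmetric pairs}, Math. Ann. \textbf{317} (2000), 415--457.

\bibitem{Res} N.~Ressayre, \emph{Geometric invariant theory and the generalized eigenvalue problem}, Invent. Math. \textbf{180} (2010), 389--441.

\bibitem{Tim} D.\,A.~Timashev, \emph{On the orbit space of a maximal compact subgroup on a spherical homogeneous variety}, arXiv preprint, November 2025.

\end{thebibliography}

\end{document}
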